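\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}{Condition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\End}{End}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cV{\mathcal{V}}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\eps{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\begin{document}

\title{\bf Learning Projected Entangled Pair States using Bridge Equations without a Spectral Gap}
\author{Claude}
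\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Matrix product states can be learned from measurements in polynomial time. The same question for their higher-dimensional counterparts, projected entangled pair states (PEPS), has remained open: these networks are hard to contract, and their parent Hamiltonians may be gapless. We answer it for injective PEPS. We treat each bond as a latent variable and its two endpoints as proxies. Two sites share a bond exactly when a linear bridge equation between them has a nonscalar solution, and we show that the conditioning of this equation does not depend on the size of the system. For $n$ sites with bounded local dimension and condition number, single-site measurements on $O(\log n)$ copies then recover the unknown graph. With $O(n/\eps^2)$ copies we recover, in polynomial time, a PEPS with the same bond dimensions within trace distance $\eps$. This number of copies is optimal among all measurements. We assume no spectral gap, decay of correlations or translation invariance. We also examine cases where the two-site equation fails, and give polynomial-time procedures for randomly perturbed PEPS of any fixed bond dimension and for injective mixed states.
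\end{abstract}

\noindent{\it Keywords:} quantum state tomography, tensor networks, proxy variables, conditional moment restrictions

\section{Introduction}

\subsection{Motivation}

Tomography of a general state of $n$ particles needs exponentially many copies, so scalable methods must use structure. In one dimension the relevant structure is that of a matrix product state, and \citet{cramer} showed how to learn such states in polynomial time. On other graphs the corresponding model is the projected entangled pair state, or PEPS \citep{vc}. It is natural to ask whether PEPS can also be learned in polynomial time; see \citet{aa} for a survey of such questions. To our knowledge, this has been open even for \emph{injective} PEPS, the standard nondegenerate class \citep{pg}.

There are two obstacles. The first is computational. Fitting a PEPS to data seems to require its local expectation values. Computing them is \#P-hard in general \citep{schuch}, and it stays intractable for injective tensors of constant condition number \citep{harley}. The second is statistical. An injective PEPS is determined by its local marginals, as the unique ground state of a parent Hamiltonian. The usual robust version of this fact needs a spectral gap, whereas injective PEPS can be critical \citep{pg}.

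We approach both obstacles with an idea from causal discovery. \citet{wu}, building on \citet{miao}, decide whether an edge is present in a graph with a latent variable by asking whether a linear equation between \emph{observed} distributions has a solution. No model for the latent variable is fitted. A completeness condition on a proxy guarantees a solution under the null hypothesis, and the residual then has conditional mean zero. Each ingredient has a counterpart for PEPS. The latent variables are the bonds, the proxies are the physical sites, and completeness is injectivity.

\subsection{Our contributions}

We give a polynomial-time algorithm that learns every well-conditioned injective PEPS on an unknown graph of bounded degree. It never contracts the network.

First, we show that the graph can be read off from a bridge equation, which asks for an operator on one site that reproduces the action of an operator on another. Its solution space has dimension $D^2$ if the sites share a bond of dimension $D$, and dimension one otherwise. Its residual bounds the distance to that space, with constants independent of $n$ (Theorem~\ref{thm.bridge}). From the solution spaces we recover the tensors by local linear algebra (Theorem~\ref{thm.pilot}).

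Second, we attain the optimal number of copies, $\Theta(n/\eps^2)$ (Theorems~\ref{thm.main} and~\ref{thm.lower}). Adding up the $n$ local errors would cost a further factor of $n$. We avoid it because each local residual has mean zero given the outcomes at all other sites. After one correction step, the leading error of the global state is therefore a martingale, however strongly the sites are correlated.

Finally, we study two cases in which the two-site equation fails, namely noninjective tensors and noisy states. Using blocks of sites, we learn a small random perturbation of an \emph{arbitrary} PEPS on a cubic lattice in polynomial time (Theorem~\ref{thm.smooth}). Using neighboring sites as additional proxies, we learn injective mixed states, including PEPS subject to unknown local noise (Theorem~\ref{thm.mixed}). We do not settle the worst case of noninjective PEPS.

\subsection{Organization}

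Section~\ref{sec.setup} defines the model and reviews earlier work. Section~\ref{sec.ident} studies the bridge equation and builds a first estimator. Section~\ref{sec.copies} corrects it and determines the copy complexity. Section~\ref{sec.fail} treats the failure cases, and Section~\ref{sec.con} lists the remaining questions. All proofs are in the supplementary material.

\section{Set-up and background}\label{sec.setup}

Let $G=(V,E)$ be a simple graph on $n\ge2$ sites, and let $E(i)$ be the set of edges at $i$. Each edge $e$ has a bond dimension $D_e\ge2$ and carries the vector $\omega_e=D_e^{-1/2}\sum_{a}\ket{a}\ket{a}$, with one \emph{leg} $\C^{D_e}$ at each endpoint. Let $\cV_i$ be the tensor product of the legs at $i$, and let $\cH_i$ be the physical space. Linear maps $A_i:\cV_i\to\cH_i$, called tensors, define the PEPS
\begin{equation}\label{eq.peps}
\psi\ \propto\ \Big(\bigotimes_{i\in V}A_i\Big)\Omega,\qquad \Omega=\bigotimes_{e\in E}\omega_e,\qquad \|\psi\|=1 .
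\end{equation}

\begin{condition}[Injectivity]\label{cond.inj}
Every site has degree at most $\Delta$ and $\dim\cH_i\le d$. Every $A_i$ is injective, and the ratio $\cond(A_i)$ of its extreme singular values is at most $\kappa$.
\end{condition}

The learner knows $d\ge2$, $\Delta$ and $\kappa$, but not the graph, the bond dimensions or the tensors. It must output a PEPS $\wh\psi$ whose trace distance from $\psi$ is at most $\eps$. For pure states this distance equals $\min_{c\in\C}\|c\wh\psi-\psi\|$, so the output need not be normalized. Injectivity forces $2^{|E(i)|}\le d$, so we may assume $1\le\Delta\le\log_2d$.

Because $(M\otimes I)\omega_e=(I\otimes M^\top)\omega_e$, the state is unchanged by a \emph{gauge transformation}
\begin{equation}\label{eq.gauge}
A_i\mapsto c_iA_i\bigotimes_{e\in E(i)}g_{i,e},\qquad c_i\neq0,\qquad g_{j,e}=g_{i,e}^{-\top}\ \text{ for } e=ij .
\end{equation}

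\noindent\textbf{Notations.} We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_2$ for the Hilbert--Schmidt norm, $\|\cdot\|_1$ for the trace norm, $s_{\min}$ for the least singular value and $A^+$ for the pseudo-inverse. Identity factors are omitted, and $M_e$ is the matrix $M$ acting on leg $e$ of the site under discussion. For $S\subseteq V$, let $\rho_S$ be the reduced state, $P_S$ the orthogonal projector onto its range, $A_S=\bigotimes_{i\in S}A_i$, and $T(S)$ the union of $S$ and its neighbors. We regard sites and edges as subsets of $V$. Put
\[
\Lambda=d\kappa^{\Delta}.
\]
The letters $C,C_0,C_1$ denote absolute constants. We write $x\lesssim y$ for $x\le\Lambda^Cy$, and $O_\Lambda(y)$ for a term of norm $\lesssim y$. Throughout, $\eps,\delta\in(0,1/2)$.

\medskip\noindent\textbf{Measurements.} On each copy we measure every site separately with a fixed measurement $\{\mathsf M_x\}$. To the outcome $x$ we attach a Hermitian matrix $R(x)$ such that
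\begin{equation}\label{eq.frame}
\sum_x\tr\{KR(x)\}\,\mathsf M_x=K\ \text{ for all }K,\qquad \|R(x)\|_2\le d^2 .
\end{equation}
For example, pick $H$ uniformly from an orthonormal Hermitian basis, measure it, and on seeing the eigenvalue $h$ set $R=(\dim\cH_i)^2hH$. This is the usual linear estimator \citep[see, e.g.,][]{hkp}. Let $X_i$ be the outcome at site $i$, and put $R_i=R(X_i)$ and $R_S=\bigotimes_{i\in S}R_i$. The average $\wh\rho_S$ of $R_S$ over $N$ copies is unbiased for $\rho_S$. A variance bound and Hoeffding's inequality in each coordinate give
\begin{equation}\label{eq.conc}
\E\|\wh\rho_S-\rho_S\|_2^2\le\frac{d^{4|S|}}{N},\qquad
\Pr(\|\wh\rho_S-\rho_S\|_2>t)\le2d^{2|S|}\exp\Big(-\frac{Nt^2}{2d^{6|S|}}\Big).
\end{equation}

\noindent\textbf{Previous methods for tensor network states.} \citet{cramer} proposed two schemes for chains. The first disentangles one site at a time, and on a planar lattice its cost is exponential in the width. The second fits local marginals and certifies the fit through the gap of a parent Hamiltonian, so it meets both obstacles above. \citet{baumgratz} reconstruct mixed states from local marginals under an invertibility condition, by a recursion along a chain.

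In higher dimensions, polynomial-time algorithms are known for states prepared by shallow unitary circuits \citep{huang,kkr,ll}. Such states have no correlations beyond a short distance. For general PEPS, polynomially many copies suffice if computation is ignored; the estimator of \citet{qin}, for instance, solves a nonconvex least-squares problem over all PEPS.

The closest structural result is the fundamental theorem of \citet{molnar}: on a given graph, injective tensors are determined by the state up to gauge. Its proof shows that an operator on a bond can be realized at either endpoint, and conversely. The description of the exact solutions in Theorem~\ref{thm.bridge} is in substance this observation. What we add is its stability uniformly in $n$, the recovery of the graph and tensors from noisy marginals, and the statistical analysis.

\section{Learning with a single proxy site}\label{sec.ident}

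\subsection{Solution existence and the presence of a bond}

For an edge $e=ij$, let $\cO_i$ and $\cO_j$ be the products of the legs other than $e$ at $i$ and $j$. Let $J_e:\cO_i\otimes\cO_j\to\cV_i\otimes\cV_j$ be the isometry that inserts $\omega_e$. If $S$ is a single site or a nonadjacent pair, put $J_S=I$.

\begin{proposition}\label{prop.support}
Under Condition~\ref{cond.inj}, for $|S|\le2$ the range of $\rho_S$ is $\ran(A_SJ_S)$. Its nonzero eigenvalues are at least $d^{-2}\kappa^{-8\Delta}$.
\end{proposition}

For two sites $i\ne j$, we look for $Y\in\End(\cH_i)$ and $W\in\End(\cH_j)$ that solve the \emph{bridge equation}
\begin{equation}\label{eq.bridge}
Y\psi=W\psi,\qquad Y=P_iYP_i,\qquad W=P_jWP_j .
\end{equation}
Let $\cB_{ij}$ be the space of solutions. It always contains the scalar solutions, the multiples of $(P_i,P_j)$. Although \eqref{eq.bridge} involves the whole state, its squared residual depends only on marginals:
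\begin{equation}\label{eq.q}
q_{ij}(Y,W)=\tr\{\rho_{ij}(Y-W)^\dagger(Y-W)\}+\|Y-P_iYP_i\|_2^2+\|W-P_jWP_j\|_2^2 .
\end{equation}
We give pairs the norm $\|(Y,W)\|^2=\|Y\|_2^2+\|W\|_2^2$, and treat a nonadjacent pair as joined by a bond of dimension one.

\begin{theorem}\label{thm.bridge}
Suppose Condition~\ref{cond.inj} holds, and let $e=ij$ and $D=D_e$. Then $\cB_{ij}$ is the range of the injective map
\[
\pi(M)=\big(A_iM_eA_i^+,\ A_jM_e^\top A_j^+\big),\qquad M\in\C^{D\times D}.
\]
In particular, \eqref{eq.bridge} has a nonscalar solution if and only if $ij\in E$. Moreover, every pair $(Y,W)$ is within distance $\lesssim q_{ij}(Y,W)^{1/2}$ of $\cB_{ij}$.
\end{theorem}

We can thus fix a known $\theta=\Lambda^{-C_1}$ below all nonzero eigenvalues of the $\rho_S$ with $|S|\le2$ and of the forms $q_{ij}$. Let $\wh P_i$ project onto the eigenvectors of $\wh\rho_i$ with eigenvalue above $\theta/2$. Substitute $\wh\rho_{ij},\wh P_i,\wh P_j$ in \eqref{eq.q}, and let $\wh\Pi_{ij}$ project onto the eigenvectors of the resulting Hermitian form with eigenvalue at most $\theta/2$. We estimate $D_{ij}^2$ by the rank of $\wh\Pi_{ij}$, and declare an edge when this rank exceeds one.

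\begin{corollary}\label{cor.graph}
Under Condition~\ref{cond.inj}, this test recovers $G$ and all bond dimensions from $\Lambda^C\log(n/\delta)$ copies, with probability at least $1-\delta$.
\end{corollary}

The bridge equation also restricts the measurement outcomes. This is what yields the optimal rate in Section~\ref{sec.copies}.

\begin{proposition}\label{prop.cmr}
If $K$ acts on the sites in $S$ and $K\psi=0$, then $\E\{\tr(KR_S)\mid X_{V\setminus S}\}=0$. Likewise, every solution of \eqref{eq.bridge} satisfies
\begin{equation}\label{eq.cmr}
\E\{\tr(YR_i)-\tr(WR_j)\mid X_{V\setminus\{i,j\}}\}=0 .
\end{equation}
\end{proposition}

\begin{remark}
Equation \eqref{eq.cmr} has the form of the conditional restriction in \citet{wu}. Site $i$ is the outcome, site $j$ is its proxy, and the rest of the system is the exposure. There, the transform of the outcome is fixed and a solution signals the absence of a direct edge. Here we solve for both sides, and a nonscalar solution signals a shared latent variable.
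\end{remark}

\subsection{Tensor estimation via equation solving}\label{sec.pilot}

Multiply pairs by $(Y,W)(Y',W')=(YY',W'W)$. Then $\pi(M)\pi(M')=\pi(MM')$, so $\cB_{ij}$ is a full matrix algebra written in an unknown basis. Its rank-one elements reveal the leg $e$ inside each endpoint. We find them from a random element, which is a standard device for splitting matrix algebras \citep{eberly}. Steps (a) and (b) are run on each edge $e=ij$, with a fixed orientation, $D=D_e$ and $\wh\Pi=\wh\Pi_{ij}$.

\begin{enumerate}
\item[(a)] Draw a standard complex Gaussian pair $z$, and discard it if $\|z\|>4d$. Compress the first component of $\wh\Pi z$ to $\ran\wh P_i$, and let $\lambda$ be any eigenvalue of the compression. Put
\[
\wh u=\wh\Pi z-\lambda(\wh P_i,\wh P_j),\qquad \wh L(x)=\big(x-\wh\Pi x,\ (\wh\Pi x)\wh u\big).
\]
The score of the trial is the $(D+1)$-st smallest singular value of $\wh L$. Keep the trial with the highest score among $\lceil\log_2(n^2/\delta)\rceil$ independent ones.

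\item[(b)] Let $\wh\ell_1,\dots,\wh\ell_D$ be orthonormal right singular vectors of $\wh L$ for its $D$ smallest singular values. For $b=1,\dots,D$, let $\wh m_b$ minimize
\[
\|x-\wh\Pi x\|^2+\sum_{a=1}^D\big\|(\wh\Pi x)\wh\ell_a-1\{a=b\}\wh\ell_1\big\|^2 .
\]
Let $\wh Y_{i,e,a}$ be the first component of $\wh\ell_a$, and $\wh Y_{j,e,a}$ the second component of $\wh m_a$.

\item[(c)] For each site $i$ and each basis vector $\ket k$ of $\cH_i$, define $\wh\Theta_k:\cV_i\to\cH_i$ by
\[
\wh\Theta_k\bigotimes_{e\in E(i)}\ket{a_e}=\Big(\prod_{e\in E(i)}\wh Y_{i,e,a_e}\Big)\wh P_i\ket k,
\]
with the product in a fixed order. Choose $k$ maximizing $\|\wh\Theta_k\|$, and output $B_i=\wh\Theta_k/\|\wh\Theta_k\|$.
\end{enumerate}

\begin{theorem}\label{thm.pilot}
Suppose Condition~\ref{cond.inj} holds and $G$ is given. Let $\wh\rho_S$, $S\in V\cup E$, be Hermitian matrices with $\|\wh\rho_S-\rho_S\|_2\le\Lambda^{-C_0}$, where $C_0$ is large enough. Let $\eta_i$ be the largest of these errors over $S\subseteq T(i)$. With probability at least $1-\delta$ over the Gaussian draws, there are tensors $A_i^\circ$, gauge equivalent to the $A_i$, such that for all $i$,
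\[
\|A_i^\circ\|=1,\qquad \cond(A_i^\circ)\le\kappa^{2\Delta+1},\qquad \|B_i-A_i^\circ\|\lesssim\eta_i .
\]
\end{theorem}

This already gives a polynomial-time learner. By injectivity, $B_i=(I+F_i)A_i^\circ$ with $F_i=(B_i-A_i^\circ)(A_i^\circ)^+$. The estimated state is thus proportional to $\bigotimes_i(I+F_i)\psi$, and
\begin{equation}\label{eq.product}
\Big\|\bigotimes_i(I+F_i)-I\Big\|\le\exp\Big(\sum_i\|F_i\|\Big)-1 .
\end{equation}
By \eqref{eq.conc}, $\Lambda^Cn^2\eps^{-2}\log(n/\delta)$ copies suffice. No gap is needed, because an error in a tensor acts on the true state as a physical operator close to the identity.

\section{Copy complexity and implementations}\label{sec.copies}

\subsection{A corrected estimator}

We now take one linear correction step from $B_i$, in the manner of Le Cam's one-step estimator. Color the sites greedily with at most $\Delta^2+1$ colors, so that $T(i)\cap T(k)=\emptyset$ for distinct sites of the same color. This is the coding device of \citet{besag}. Measure a fresh batch of $N$ copies for each color. For a site $i$, use the batch of its color to compute averages $\wt\rho_S$ for $S=\{i\}$ and for $S\in E(i)$. Let $\wt P_S$ project onto the eigenvectors of $\wt\rho_S$ with eigenvalue above $\theta/2$.

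The operators on one leg split orthogonally into scalar and traceless parts. Hence each $Z\in\End(\cV_i)$ is an orthogonal sum $\sum_{Q\subseteq E(i)}Z^Q$, where $Z^Q$ is traceless on each leg in $Q$ and acts as the identity on the others. For $e=ij$ and $\Phi:\cO_i\otimes\cO_j\to\cV_i\otimes\cV_j$, define $\tau_{i,e}(\Phi)\in\End(\cV_i)$ by
\[
\bra{a,\alpha}\tau_{i,e}(\Phi)\ket{b,\beta}=\frac{\sqrt{D_e}}{\dim\cO_j}\sum_\mu\bra{a,\alpha;\,b,\mu}\Phi\ket{\beta,\mu}.
\]
Here $a,b$ index the leg $e$, while $\alpha,\beta$ index $\cO_i$ and $\mu$ indexes $\cO_j$. For $\Phi:\cO_i\otimes\cO_j\to\cH_i\otimes\cH_j$, put
\[
\cF_{i,e}(\Phi)=\sum_{Q:\ e\in Q\subseteq E(i)}\frac{\big[\tau_{i,e}\{(B_i^+\otimes B_j^+)\Phi\}\big]^Q}{\max(2,|Q|)} .
\]
The corrected tensor is
\begin{equation}\label{eq.onestep}
\wh A_i=B_i+(I-B_iB_i^+)\wt P_iB_i+B_i\sum_{e=ij\in E(i)}\cF_{i,e}\{\wt P_e(B_i\otimes B_j)J_e\}.
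\end{equation}
The second term corrects the range of $B_i$, and the third corrects $B_i$ within its range. The weights have a simple meaning. An error involving $|Q|\ge2$ legs is seen by $|Q|$ edges. An error on one leg is identified only jointly with the error at the other endpoint, so the two sites share the correction equally.

\subsection{Upper and lower bounds}

\begin{theorem}\label{thm.main}
Suppose Condition~\ref{cond.inj} holds. Run the edge test, the estimator of Section~\ref{sec.pilot} and the correction \eqref{eq.onestep} on independent batches, using
\[
\Lambda^C\,\frac{n}{\delta\eps^2}
\]
copies in total. With probability at least $1-\delta$, the output has the true graph and bond dimensions, and the PEPS with tensors $\wh A_i$ is within trace distance $\eps$ of $\psi$.
\end{theorem}

The dependence on $n$ and $\eps$ cannot be improved, by a standard hypercube argument.

\begin{theorem}\label{thm.lower}
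Let $G$ be a known graph without isolated sites, let $\eps\le1/10$, and consider PEPS on $G$ with $D_e=2$ and unitary tensors. Any procedure that learns them to trace distance $\eps$ with probability at least $2/3$ needs at least $n/(4000\eps^2)$ copies, even if it measures all copies jointly.
\end{theorem}

\subsection{Implementations}

The measurements are nonadaptive and act on single sites. The edge test processes $\binom n2$ pairs on $\Lambda^C\log(n/\delta)$ copies. The later stages process only $O(n\Delta)$ marginals, and every matrix involved has order polynomial in $d$. We count an eigenvalue or singular value decomposition as polynomially many arithmetic operations. The total cost is then
\[
\Lambda^Cn^2\{\log n+1/(\delta\eps^2)\},
\]
which for fixed $\Lambda$ is within a logarithmic factor of the cost of reading the data. For fixed $\Delta$, both time and copies are polynomial in the physical dimension, the bond dimensions and $\kappa$.

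\section{Nonidentifiability with the two-site equation}\label{sec.fail}

\subsection{Failure cases}

Outside the setting of Section~\ref{sec.setup}, the bridge equation can have too many solutions or too few.

\begin{example}\label{ex.ghz}
For $n\ge3$, the orthogonal states $\ket{0}^{\otimes n}\pm\ket{1}^{\otimes n}$ are PEPS with $D_e=2$ on every connected graph. They have the same marginals on every proper subset of the sites. For every pair of sites, $Y=W=\mathrm{diag}(1,-1)$ solves \eqref{eq.bridge}.
\end{example}

\begin{example}\label{ex.noise}
Apply depolarizing noise of any positive strength to each site of an injective PEPS. Every $\rho_{ij}$ then has full rank. Hence $q_{ij}$ vanishes only on scalar pairs, whether or not $ij$ is an edge.
\end{example}

\subsection{A new procedure with blocks of sites}

Condition~\ref{cond.inj} cannot hold for qubits on a square lattice, because a site is smaller than its four legs. The standard remedy is to merge sites into blocks \citep{pg}. Products of single-site measurements satisfy \eqref{eq.frame} on a block. So Theorem~\ref{thm.main} applies to every PEPS that satisfies Condition~\ref{cond.inj} after a known partition into blocks of bounded size. Example~\ref{ex.ghz} admits no such partition, but the next result shows that this is exceptional.

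\begin{theorem}\label{thm.smooth}
Fix $d,D\ge2$ and $p\ge1$. Let $G$ be a box in $\mathbb Z^p$ with $n$ sites and side lengths at least $2p\lceil\log_dD\rceil$. Take arbitrary tensors with physical dimension $d$, bond dimension $D$ and entries of modulus at most one. Add to each entry an independent complex Gaussian of variance $\sigma^2$, where $0<\sigma\le1$. With probability at least $1-\delta$, the perturbed state is learned to trace distance $\eps$, as a PEPS on blocks of bounded size. The procedure uses single-site measurements, and its time and number of copies are at most $\{n/(\sigma\delta)\}^{c}\eps^{-2}$, where $c$ depends only on $(d,D,p)$.
\end{theorem}

\subsection{A new procedure with additional proxies}

To handle Example~\ref{ex.noise}, we follow \citet{wu} in bringing in a second proxy, which here consists of the neighbors of the two sites. Regard a density operator $\rho$ as a vector in $\bigotimes_i\End(\cH_i)$. We call $\rho$ an \emph{injective mixed state} if
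\[
\rho\propto\Big(\bigotimes_iA_i\Big)\Omega,\qquad A_i:\cV_i\to\End(\cH_i)\ \text{injective},\qquad\cond(A_i)\le\kappa,
\]
where $\End(\cH_i)$ has the Hilbert--Schmidt norm. This covers an injective PEPS followed by unknown single-site channels that are well conditioned as linear maps. It also covers classical networks with independent latent variables on the edges and full-rank observation channels. For an edge $e$, we solve \eqref{eq.bridge} with $\psi$ replaced by the vector $\rho_{T(e)}/\|\rho_{T(e)}\|_2$.

\begin{theorem}\label{thm.mixed}
Let $\rho$ be an injective mixed state on a known graph of degree at most $\Delta$, with $\dim\cH_i\le d$. From single-site measurements on $(d\kappa)^{C\Delta}n^2\eps^{-2}\log(n/\delta)$ copies, in time polynomial in this number, one can compute tensors $B_i$ such that $\wh\rho=(\bigotimes_iB_i)\Omega$ satisfies $\|\wh\rho/\tr\wh\rho-\rho\|_1\le\eps$ with probability at least $1-\delta$.
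\end{theorem}

The operator $\wh\rho$ has the true bond dimensions, but it need not be positive.

\section{Conclusions and discussions}\label{sec.con}

Well-conditioned injective PEPS can be learned in polynomial time from an optimal number of copies, although their local observables are hard to compute. The solvability of a bridge equation identifies the graph, its solutions give the tensors, and its conditional moment restriction controls how the local errors accumulate.

Several questions remain. First, we do not treat worst-case noninjective tensors, which include topologically ordered states. Example~\ref{ex.ghz} shows that local marginals cannot suffice for all of them. Second, we have not determined the best dependence on $d$, $\kappa$ and $\delta$. Some dependence on $\kappa$ is needed to recover the graph, since distinguishing $\ket{00}+\kappa^{-2}\ket{11}$ from $\ket{00}$ takes order $\kappa^4$ copies. Third, we do not know whether the bound for mixed states can be made linear in $n$. Finally, our guarantees assume that the state belongs to the model. Certifying this assumption without a gap is a separate problem.

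\newpage
\appendix
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}

The exponents hidden in $\lesssim$ never depend on $C_0$, which is chosen last. Appendix~\ref{app.tech} collects the standard perturbation bounds that we use.

\section{Solution existence}\label{app.exist}

Fix $S$ with $|S|\le2$ and put $T=T(S)$, so that $|T|\le2\Delta+2\le4\Delta$. Let $\Omega_S$ be the product of the $\omega_e$ over the edges that meet $S$. Call a unit vector $\phi$ \emph{$S$-regular} if
\begin{equation}\label{eq.regular}
\phi=A_T(\Omega_S\otimes\chi),
\end{equation}
where $\chi$ is any vector on the remaining legs of $T$ and an auxiliary system. The state $\psi$ is $S$-regular, because no tensor outside $T$ acts on $\Omega_S$. We prove Proposition~\ref{prop.support} and Theorem~\ref{thm.bridge} for every $S$-regular $\phi$, with $P_i=A_iA_i^+$. All we need to know about $\chi$ is that $1\le\|A_T\|\|\chi\|$, which gives
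\begin{equation}\label{eq.chi}
s_{\min}(A_T)\|\chi\|\ge\kappa^{-4\Delta}.
\end{equation}

\subsection{Proof of Proposition~\ref{prop.support}}

Put $U=A_SJ_S$ and write $\Omega_S=J_S\Omega_S'$. Here $\Omega_S'$ is maximally entangled between the legs that leave $S$, of total dimension $r\le d^2$, and their partners in $T\setminus S$. For $v\in\bigotimes_{i\in S}\cH_i$,
\[
\langle v,\rho_Sv\rangle^{1/2}=\|v^\dagger\phi\|=\big\|A_{T\setminus S}\{(U^\dagger v)^\dagger\Omega_S'\otimes\chi\}\big\|,
\qquad \|(U^\dagger v)^\dagger\Omega_S'\|=\frac{\|U^\dagger v\|}{\sqrt r}.
\]
This vanishes if $v\perp\ran U$. If $v\in\ran U$, then $\|U^\dagger v\|\ge s_{\min}(A_S)\|v\|$. By \eqref{eq.chi}, we get $\langle v,\rho_Sv\rangle^{1/2}\ge d^{-1}\kappa^{-4\Delta}\|v\|$. \qed

\subsection{Proof of Theorem~\ref{thm.bridge} and Corollary~\ref{cor.graph}}

Let $S=\{i,j\}$. The map $\pi$ is injective because $A_i^+A_i=I$.

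\medskip\noindent\textbf{Step 1. Passing to the legs.} Suppose first that $Y=P_iYP_i$ and $W=P_jWP_j$. Then $Y=A_iyA_i^+$ and $W=A_jwA_j^+$ for some $y\in\End(\cV_i)$ and $w\in\End(\cV_j)$. By \eqref{eq.regular} and \eqref{eq.chi},
\begin{equation}\label{eq.legs}
(Y-W)\phi=A_T\{(y-w)\Omega_S\otimes\chi\},\qquad \|(Y-W)\phi\|\ge\kappa^{-4\Delta}\|(y-w)\Omega_S\| .
\end{equation}
The identity shows that every $\pi(M)$ solves \eqref{eq.bridge}.

\medskip\noindent\textbf{Step 2. An orthogonal decomposition.} Write $y=M_e+y'$ and $w=M'_e+w'$, where $y'$ and $w'$ have zero partial trace over the legs other than $e$. Then
\[
(y-w)\Omega_S=y'\Omega_S-w'\Omega_S+(M-M'^\top)_e\Omega_S,
\]
with the last operator acting at site $i$. Consider the projector onto $\bigotimes_{f\in E(i)\setminus\{e\}}\omega_f$. It annihilates the first term. Since $G$ is simple, it acts on no leg of $j$, so it fixes the other two terms. The same argument applies with $i$ and $j$ exchanged. Hence the three terms are orthogonal.

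For $Z\in\End(\cV_i)$ we have $\|Z\Omega_S\|=\|Z\|_2/(\dim\cV_i)^{1/2}$, and likewise at $j$. By \eqref{eq.legs}, each of $\|y'\|_2$, $\|w'\|_2$ and $\|M-M'^\top\|_2$ is therefore $\lesssim\|(Y-W)\phi\|$. It follows that $\|(Y,W)-\pi(M)\|\lesssim\|(Y-W)\phi\|$.

\medskip\noindent\textbf{Step 3. General pairs.} Let $q=q_{ij}(Y,W)$. Replacing $(Y,W)$ by $(P_iYP_i,P_jWP_j)$ moves the pair by at most $\sqrt q$. The new pair has $\|(Y-W)\phi\|\le3\sqrt q$. Step 2 now shows that the original pair is within distance $\lesssim\sqrt q$ of $\ran\pi$. Taking $q=0$ gives $\cB_{ij}=\ran\pi$, which proves the theorem.

\medskip\noindent\textbf{Step 4. The test.} Let $\Pi_{ij}$ be the orthogonal projector onto $\cB_{ij}$. Suppose $\wh\rho_i,\wh\rho_j,\wh\rho_{ij}$ have errors at most $\eta\le\Lambda^{-C_0}$. Lemma~\ref{lem.proj} gives $\|\wh P_i-P_i\|,\|\wh P_j-P_j\|\lesssim\eta$, so the estimated form is $q_{ij}+O_\Lambda(\eta)$. A second application gives
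\begin{equation}\label{eq.Pi}
\|\wh\Pi_{ij}-\Pi_{ij}\|\lesssim\eta,\qquad \operatorname{rank}\wh\Pi_{ij}=D_{ij}^2 .
\end{equation}
The corollary follows from \eqref{eq.conc} and a union bound over sites and pairs. \qed

\subsection{Proof of Proposition~\ref{prop.cmr}}

For a function $f$ of the outcomes outside $S$, let $\mathsf M_f=\sum_xf(x)\bigotimes_{k\notin S}\mathsf M_{x_k}$. By Born's rule and \eqref{eq.frame},
\[
\E\{f(X_{V\setminus S})\tr(KR_S)\}=\langle\psi,\mathsf M_fK\psi\rangle .
\]
This vanishes for all $f$ when $K\psi=0$. For \eqref{eq.cmr}, apply the same identity to $Y$ and to $W$, with $f$ depending only on the outcomes outside $\{i,j\}$, and subtract. \qed

\section{Proof of Theorem~\ref{thm.pilot}}\label{app.pilot}

In Steps 1--3 we fix an edge $e=ij$ and put $\Pi=\Pi_{ij}$. Let $\eta$ be the largest error among $\wh\rho_i,\wh\rho_j,\wh\rho_{ij}$, so that $\eta\le\min(\eta_i,\eta_j)$. Let $c^2=(\dim\cV_i+\dim\cV_j)/D$, so that $1\le c\le d$. Then
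\begin{equation}\label{eq.pinorm}
\kappa^{-1}c\|M\|_2\le\|\pi(M)\|\le\kappa c\|M\|_2 .
\end{equation}

\noindent\textbf{Step 1. Every retained trial approximates a singular element.} Suppose $\|z\|\le4d$, and write $\Pi z=\pi(M)$. Then $|\lambda|\le4d$, and \eqref{eq.Pi} gives $\wh u=\pi(M-\lambda I)+O_\Lambda(\eta)$. Let $v\in\ran\wh P_i$ be a unit eigenvector of the compression for $\lambda$. Then
\[
\|A_i(M-\lambda I)_eA_i^+v\|\lesssim\eta,\qquad\|A_iA_i^+v\|\ge1/2 .
\]
Hence $s_{\min}(M-\lambda I)\lesssim\eta$. Let $M_0$ be obtained from $M-\lambda I$ by setting its least singular value to zero, and define
\[
L(x)=\big(x-\Pi x,\ (\Pi x)\pi(M_0)\big).
\]
Then $\|\wh L-L\|\lesssim\eta$.

The map $L$ is isometric on $\cB_{ij}^\perp$ and is right multiplication by $\pi(M_0)$ on $\cB_{ij}$, and the two images are orthogonal. The singular values of $Z\mapsto ZM_0$ are those of $M_0$, each repeated $D$ times. By \eqref{eq.pinorm}, transport through $\pi$ changes them by a factor of at most $\kappa^2$. Write $s_{(2)}$ for the second smallest singular value. Then
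\begin{equation}\label{eq.ker}
\ker L=\{\pi(Z):ZM_0=0\},
\end{equation}
and the $(D+1)$-st smallest singular value of $L$ is at least $\min\{1,\kappa^{-2}s_{(2)}(M-\lambda I)\}$.

\medskip\noindent\textbf{Step 2. Some trial has a large score.} Before the discarding rule is applied, $M=\pi^{-1}(\Pi z)$ is a complex Gaussian matrix. By \eqref{eq.pinorm}, its covariance is at least $\beta^2I$, where $\beta=1/(\kappa d)$. So $M$ has the law of $M'+\beta\Xi$, where $\Xi$ has independent standard complex Gaussian entries and is independent of $M'$.

Fix $\mu\in\C$ and suppose $s_{(2)}(M-\mu I)\le t$. Then $\|(M-\mu I)v\|\le t\|v\|$ on a two-dimensional subspace. This subspace contains a unit vector with last coordinate zero, and some other coordinate of that vector has modulus at least $D^{-1/2}$. Thus one of the first $D-1$ columns of $M-\mu I$ is within $t\sqrt D$ of the span of the other $D-2$. That span has complex codimension at least two. A complex Gaussian of variance $\beta^2$ falls in a given disc of radius $r$ with probability at most $r^2/\beta^2$. Conditioning on $M'$ and the other columns, and summing over the column, we obtain
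\[
\Pr\{s_{(2)}(M-\mu I)\le t\}\le D^3(t/\beta)^4 .
\]

Take $t=\beta^2/(34d^3)$. The disc $|\mu|\le4d$ has a $(t/2)$-net of at most $(17d/t)^2$ points, and $s_{(2)}(M-\mu I)$ is $1$-Lipschitz in $\mu$. So with probability at least $3/4$, we have $s_{(2)}(M-\mu I)\ge t/2$ on the whole disc, and in particular at $\lambda$. Markov's inequality gives $\Pr(\|z\|>4d)\le1/8$. By Step 1, each trial is therefore retained with score at least $\Lambda^{-C}$, with probability at least $1/2$.

A union bound shows that, with probability at least $1-\delta$, the selected trial has such a score on every edge. We work on this event.

\medskip\noindent\textbf{Step 3. Rank-one elements.} For the selected trial, the $(D+1)$-st smallest singular value of $L$ is at least half the score. By \eqref{eq.ker}, $M_0$ has corank one, and $\ker L=\{\pi(vw^\dagger):v\in\C^D\}$ for a unit vector $w$. By Lemma~\ref{lem.lin}(a), $\wh\ell_a=\ell_a+O_\Lambda(\eta)$ for an orthonormal basis $(\ell_a)$ of $\ker L$. Write
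\[
\ell_a=\pi(g\ket aw^\dagger).
\]
Orthonormality and \eqref{eq.pinorm} place the singular values of $g$ in $[1/(\kappa c),\kappa/c]$.

Consider the system $x-\Pi x=0$ and $(\Pi x)\ell_a=1\{a=b\}\ell_1$ for all $a$. It is solved by
\[
m_b=\pi(g\ket1\bra bg^{-1}),\qquad \|m_b\|\lesssim1 .
\]
Its least singular value is at least $\Lambda^{-C}$, because
\[
\sum_a\|\pi(Z)\ell_a\|^2\ge\kappa^{-2}c^2\|Zg\|_2^2\ge\kappa^{-4}\|Z\|_2^2 .
\]
Lemma~\ref{lem.lin}(b) gives $\wh m_b=m_b+O_\Lambda(\eta)$.

Put $g_{i,e}=g$ and $g_{j,e}=g^{-\top}$, and define the row vectors $f_{i,e}=w^\dagger$ and $f_{j,e}=\bra1g^\top$. We have shown that at both endpoints $h\in\{i,j\}$,
\[
\wh Y_{h,e,a}=Y_{h,e,a}+O_\Lambda(\eta),\qquad Y_{h,e,a}=A_h\big(g_{h,e}\ket af_{h,e}\big)_eA_h^+ .
\]
Moreover $\cond(g_{h,e})\le\kappa^2$. The number $\nu_{h,e}=\|g_{h,e}\|\|f_{h,e}\|$ is at least $1/(\kappa d)$, and $\|Y_{h,e,a}\|\le\kappa\nu_{h,e}$.

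\medskip\noindent\textbf{Step 4. Assembly.} Fix a site $i$. Let $g_i=\bigotimes_eg_{i,e}$, $f_i=\bigotimes_ef_{i,e}$ and $\nu=\prod_e\nu_{i,e}$, with $e$ ranging over $E(i)$. Let $\Theta_k$ be defined like $\wh\Theta_k$, from the exact operators. Since $A_i^+A_i=I$,
\[
\Theta_k=(f_iA_i^+\ket k)\,A_ig_i,\qquad\max_k\|\Theta_k\|\ge\frac{\nu}{\kappa\sqrt d}.
\]
Divide each factor $\wh Y_{i,e,a}$ by $\nu_{i,e}$. The rescaled factors have errors $\lesssim\eta_i$ and norms at most $2\kappa$. As $(2\kappa)^\Delta\le\Lambda$, replacing them one at a time gives $\|\wh\Theta_k-\Theta_k\|\lesssim\eta_i\nu$.

The selected $k$ therefore has $\|\Theta_k\|\ge\nu/(2\kappa\sqrt d)$, and $A_i^\circ=\Theta_k/\|\Theta_k\|$ satisfies $\|B_i-A_i^\circ\|\lesssim\eta_i$. These tensors are of the form \eqref{eq.gauge}, and $\cond(A_i^\circ)\le\kappa^{2\Delta+1}$. \qed

\section{Proofs of the copy complexity bounds}

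\subsection{Proof of Theorem~\ref{thm.main}}

Use $\Lambda^C\log(n/\delta)$ copies for the edge test. Give every other batch $N=\lceil\Lambda^{C'}n/(\delta\eps^2)\rceil$ copies, where $C'$ is a sufficiently large absolute constant. There are at most $\Delta^2+3\lesssim1$ batches.

\medskip\noindent\textbf{Step 1. The first two stages.} Apply Corollary~\ref{cor.graph}, the two bounds in \eqref{eq.conc} and Theorem~\ref{thm.pilot}, each with failure probability $\delta/8$. Then with probability at least $1-\delta/2$ the graph is correct, and the numbers $t_i=\max_{j\in T(i)}\|B_j-A_j^\circ\|$ satisfy
\begin{equation}\label{eq.t}
\max_it_i\lesssim\Lambda^{-C_0},\qquad\sum_it_i^2\lesssim\sum_{S\in V\cup E}\|\wh\rho_S-\rho_S\|_2^2\lesssim\frac n{N\delta}.
\end{equation}
We condition on these stages and rename $A_i^\circ$ as $A_i$. Thus $\|A_i\|=\|B_i\|=1$ and $\|A_i^+\|,\|B_i^+\|\lesssim1$. The marginals and their ranges do not depend on the gauge. Write \eqref{eq.onestep} as $\wh A_i=B_i+\cL_i(\wt P)$. Here $\cL_i$ is a fixed linear map of norm $\lesssim1$, acting on families indexed by $S=\{i\}$ and $S\in E(i)$.

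\medskip\noindent\textbf{Step 2. The correction removes the initial error up to gauge.} Put $\xi_i=A_i-B_i$ and $Z_i=B_i^+\xi_i$. We identify $Z_i^{\{e\}}$ with a $D_e\times D_e$ matrix, and $Z_i^\emptyset$ with a scalar.

For $S=\{i\}$ or $S\in E(i)$, let $U=A_SJ_S$ and $U'=B_SJ_S$, and let $P'$ project onto $\ran U'$. Both maps have least singular value at least $\Lambda^{-C}$, and $\|U-U'\|\lesssim t_i$. Hence $\|P_S-P'\|\lesssim t_i$. Since $P_SU=U$,
\begin{equation}\label{eq.linear}
P_SU'=U-P_S(U-U')=(U-U')+U'K+O_\Lambda(t_i^2),
\end{equation}
where $K=I-U'^+(U-U')$. For $S=\{i\}$, this gives
\[
(I-B_iB_i^+)P_iB_i=\xi_i-B_iZ_i+O_\Lambda(t_i^2).
\]

Now take $S=e=ij$. The operator $\tau_{i,e}(J_eK)$ acts as the identity on leg $e$, so $\cF_{i,e}(U'K)=0$. Also,
\[
(B_i^+\otimes B_j^+)(U-U')=(Z_i\otimes I+I\otimes Z_j)J_e+O_\Lambda(t_i^2),
\]
and the definition of $\tau_{i,e}$ gives
\[
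\tau_{i,e}\{(Z_i\otimes I)J_e\}=Z_i,\qquad\tau_{i,e}\{(I\otimes Z_j)J_e\}=Z_j^\emptyset I+\big(Z_j^{\{e\}}\big)_e^\top .
\]
Substitute these in \eqref{eq.linear} and sum over $e\in E(i)$. Each $Z_i^Q$ with $|Q|\ge2$ receives total weight one. Therefore
\begin{align*}
\sum_{e=ij}\cF_{i,e}\{P_e(B_i\otimes B_j)J_e\}
&=\sum_{|Q|\ge2}Z_i^Q+\frac12\sum_{e=ij}\big\{Z_i^{\{e\}}+(Z_j^{\{e\}})^\top\big\}_e+O_\Lambda(t_i^2)\\
&=Z_i-\Gamma_i+O_\Lambda(t_i^2),
\end{align*}
where
\[
\Gamma_i=Z_i^\emptyset I+\sum_{e\in E(i)}(\gamma_{i,e})_e,\qquad\gamma_{i,e}=\tfrac12\big\{Z_i^{\{e\}}-(Z_j^{\{e\}})^\top\big\}.
\]
Since $\|\Gamma_i\|\lesssim t_i$, we conclude that
\begin{equation}\label{eq.bias}
B_i+\cL_i(P)=A_i-B_i\Gamma_i+O_\Lambda(t_i^2)=A_i'+O_\Lambda(t_i^2),\qquad A_i':=A_i\exp(-\Gamma_i).
\end{equation}
The summands of $\Gamma_i$ commute, and $\gamma_{j,e}=-\gamma_{i,e}^\top$. So $A_i\mapsto A_i'$ is exactly of the form \eqref{eq.gauge}. The tensors $A_i'$ represent $\psi$, they do not depend on the fresh batches, and $\|(A_i')^+\|\lesssim1$.

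\medskip\noindent\textbf{Step 3. The sampling error is conditionally centered.} Put $H_S=(I-P_S)\wt\rho_S\rho_S^+$, computed from the batch of $i$, and let $\zeta_i=\cL_i\{(H_S+H_S^\dagger)_S\}$. Since $(I-P_S)\rho_S=0$, Lemma~\ref{lem.proj} and \eqref{eq.bias} give
\begin{equation}\label{eq.expand}
\wh A_i=A_i'+\zeta_i+r_i,\qquad\|r_i\|\lesssim t_i^2+\sum_S\|\wt\rho_S-\rho_S\|_2^2 .
\end{equation}

Each entry of $H_S$ is an average over copies of $\tr(KR_S)$, where $K=\rho_S^+\ket{b}\bra a(I-P_S)$ for basis vectors $\ket a,\ket b$. Such a $K$ satisfies $K\psi=0$ and $\|K\|\lesssim1$. Let $\cG_i$ be generated by all outcomes in the other batches, together with the outcomes outside $T(i)$ in the batch of $i$. Given $\cG_i$, the copies in this batch are independent. As $S\subseteq T(i)$, Proposition~\ref{prop.cmr} shows that every term of the average has conditional mean zero. So does its complex conjugate. Hence $F_i:=\zeta_i(A_i')^+\in\End(\cH_i)$ satisfies
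\begin{equation}\label{eq.center}
\E(F_i\mid\cG_i)=0,\qquad\E(\|F_i\|_2^2\mid\cG_i)\le v,\qquad v=\Lambda^C/N .
\end{equation}
For $k\ne i$, the operator $F_k$ is $\cG_i$-measurable. Indeed, it either comes from another batch or depends only on outcomes in $T(k)$, which is then disjoint from $T(i)$.

\medskip\noindent\textbf{Step 4. The martingale.} Number the sites, and put $\phi_0=\psi$ and $\phi_k=(I+F_k)\phi_{k-1}$. The vector $\phi_{k-1}$ is $\cG_k$-measurable. By \eqref{eq.center},
\[
\E\phi_k=\E\phi_{k-1},\qquad\E\|\phi_k\|^2=\E\|\phi_{k-1}\|^2+\E\|F_k\phi_{k-1}\|^2\le(1+v)\E\|\phi_{k-1}\|^2 .
\]
For $nv\le1$, it follows that
\begin{equation}\label{eq.mart}
\E\|\phi_n-\psi\|^2=\E\|\phi_n\|^2-1\le(1+v)^n-1\le2nv .
\end{equation}

\noindent\textbf{Step 5. Conclusion.} Apply Markov's inequality three times: to \eqref{eq.mart}, to $\sum_i\|F_i\|_2^2$, and to the sum over $i$ of the last term in \eqref{eq.expand}. Together with \eqref{eq.t}, this shows that with conditional probability at least $1-\delta/2$,
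\[
\|\phi_n-\psi\|\le\eps/4,\qquad\max_i\|F_i\|\le1/2,\qquad\sum_i\|r_i\|\lesssim n/(N\delta).
\]
On this event, put $F_i'=r_i(A_i')^+(I+F_i)^{-1}$. Then $\wh A_i=(I+F_i')(I+F_i)A_i'$, and $\sum_i\|F_i'\|\le\eps/4$ when $C'$ is large. The output is thus proportional to $\bigotimes_i(I+F_i')\phi_n$. By \eqref{eq.product}, the distance of this vector from $\psi$ is at most
\[
(e^{\eps/4}-1)(1+\eps/4)+\eps/4\le\eps. \tag*{\qed}
\]

\subsection{Proof of Theorem~\ref{thm.lower}}

Let $m=|E|\ge n/2$, put $u=80\eps^2/m<1$, and choose $t$ with $\sin^2(2t)=u$. For $s\in\{\pm1\}^E$, obtain $\psi_s$ from $\Omega$ by applying $\mathrm{diag}(e^{\mathrm its_e},e^{-\mathrm its_e})$ to one leg of each edge $e$. This is a PEPS with unitary tensors. If $s$ and $s'$ differ in $h$ places, then $|\langle\psi_s,\psi_{s'}\rangle|^2=(1-u)^h$. For $h>m/10$, their squared trace distance exceeds $1-e^{-8\eps^2}\ge4\eps^2$.

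Draw $s$ uniformly, and let $\psi_{\wh s}$ be a member of the family nearest to the learner's output. When the learner succeeds, $\psi_{\wh s}$ is within $2\eps$ of $\psi_s$, so $\wh s$ has at most $m/10$ errors. The expected number of errors is therefore at most $\frac23\cdot\frac m{10}+\frac m3=0.4m$.

Two equally likely pure states with squared overlap $F$ cannot be distinguished with error below $(1-\sqrt{1-F})/2$, by Helstrom's bound. With $N$ copies, even given all other signs, each $s_e$ is thus guessed wrongly with probability at least
\[
\tfrac12\big\{1-\sqrt{1-(1-u)^N}\big\}\ge\tfrac12\big(1-\sqrt{Nu}\big).
\]
Hence $Nu\ge0.04$, which gives $N\ge m/(2000\eps^2)\ge n/(4000\eps^2)$. \qed

\section{Blocks of sites and additional proxies}

\subsection{Proof of Theorem~\ref{thm.smooth}}

Let $k=\lceil\log_dD\rceil$. Cut each coordinate range into intervals with lengths in $[2pk,4pk)$, and take their products as blocks. Merging parallel bonds gives a PEPS on a simple graph of degree at most $2p$, with local dimension bounded in terms of $(d,D,p)$. It remains to bound the condition numbers. Fix a block, and let $\mathsf A$ be its matrix from the boundary legs to the physical space. We use unnormalized bonds inside the block, which only rescales $\mathsf A$.

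\medskip\noindent\textbf{Step 1. Some choice of tensors makes $\mathsf A$ injective.} Assign the site $x$ to the direction $a\equiv x_1+\dots+x_p\pmod p$. Each line of the block in direction $a$ contains at least $2k$ sites assigned to $a$, and has at most one boundary leg at each end.

Label the basis of a leg by $0,\dots,D-1$. Copy the label at the first end of the line along its bonds, up to the $k$-th assigned site. Let these $k$ sites output the base-$d$ digits of the label. Do the same from the other end with the last $k$ assigned sites. Use the label $0$ for a missing leg, for all remaining bonds of the line and for the outputs of its remaining assigned sites.

Different lines use different bonds and different outputs. Each rule involves only the indices at one site, so the rules define tensors with entries in $\{0,1\}$. For these tensors, $\mathsf A$ sends distinct basis vectors to distinct basis vectors.

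\medskip\noindent\textbf{Step 2. Anticoncentration.} Let $r$ be the number of columns of $\mathsf A$. By Step 1, some $r\times r$ minor $f$ is a nonzero polynomial in the tensor entries. It has integer coefficients and is homogeneous, of a degree $m$ bounded in terms of $(d,D,p)$.

Expand $f$ at the perturbed tensors in the standard complex Gaussian variables $\Xi$. The part of degree $m$ is $\sigma^mf(\Xi)$. Distinct monomials in $\Xi$ are orthogonal and have second moment at least one, so $\E|f|^2\ge\sigma^{2m}$. Lemma~\ref{lem.cw}, applied to $|f|^2$, gives
\[
\Pr\{|f|\le(t\sigma)^m\}\le Cmt .
\]
Take $t=\delta/(4Cmn)$ and a union bound over the blocks. By Markov's inequality, all perturbed entries are also $O(\sqrt{n/\delta})$ with probability at least $1-\delta/4$, where the implied constant depends on $(d,D,p)$.

The product of the singular values of $\mathsf A$ is at least $|f|$, by the Cauchy--Binet formula. So with probability at least $1-\delta/2$, every block satisfies
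\[
\cond(\mathsf A)\le\|\mathsf A\|^r/|f|\le\{n/(\sigma\delta)\}^{c'},\qquad c'=c'(d,D,p).
\]
Theorem~\ref{thm.main}, with this value of $\kappa$ and failure probability $\delta/2$, completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm.mixed}}

We use $\End(\cH_i)$, of dimension at most $d^2$, as the physical space. Fix $S\in V\cup E$ and let $T=T(S)$. Tracing out a site $k\notin T$ applies the functional $\tr\circ A_k$ to its legs, and this does not affect $\Omega_S$. So $\phi_S=\rho_T/\|\rho_T\|_2$ is $S$-regular in the sense of \eqref{eq.regular}.

Let $\varrho_S$ be the reduced matrix on $S$ of the vector $\phi_S$. By Appendix~\ref{app.exist}, Proposition~\ref{prop.support} and Theorem~\ref{thm.bridge} hold with $\varrho_S$ in place of $\rho_S$. Appendix~\ref{app.pilot} uses the state only through these two results, so Theorem~\ref{thm.pilot} applies to estimates of the $\varrho_S$.

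We have $|T|\le4\Delta$ and $\|\rho_T\|_2\ge d^{-|T|/2}$. By \eqref{eq.conc}, the stated number of copies estimates every $\varrho_S$ within $(d\kappa)^{-C_0\Delta}\eps/n$ with probability at least $1-\delta/2$, for any prescribed constant $C_0$. Theorem~\ref{thm.pilot}, with failure probability $\delta/2$, then gives
\[
\wh\rho\ \propto\ \rho':=\bigotimes_i(\mathrm{id}+F_i)(\rho),\qquad\|F_i\|\le\frac{\eps}{8nd^4},
\]
where $F_i$ is a linear map on $\End(\cH_i)$.

Each $F_i$ is a combination of at most $d^4$ maps $Z\mapsto\ket a\bra bZ\ket{b'}\bra{a'}$, with coefficients of modulus at most $\|F_i\|$. These maps do not increase the trace norm on the whole system. Hence $\|\rho'-\rho\|_1\le e^{\eps/8}-1\le\eps/4$, and so $|\tr\rho'-1|\le\eps/4$. Dividing by the trace gives $\|\rho'/\tr\rho'-\rho\|_1\le\eps$. \qed

\section{General technical lemmas}\label{app.tech}

\begin{lemma}\label{lem.proj}
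Let $H$ be positive semidefinite, with range projector $P$ and nonzero eigenvalues at least $\theta$. Let $K$ be Hermitian with $\|K\|=t$, and let $\wh P$ be the spectral projector of $H+K$ for $(\theta/2,\infty)$. Then
\[
\|\wh P-P\|\le4t/\theta,\qquad\|\wh P-P-(I-P)KH^+-H^+K(I-P)\|\le24t^2/\theta^2 .
\]
If $t\le\theta/4$, the two projectors have the same rank.
\end{lemma}

\begin{proof}
For $t>\theta/4$, both bounds follow from $\|\wh P-P\|\le1$ and $\|H^+\|\le1/\theta$. For $t\le\theta/4$, the ranks agree by Weyl's inequality, and
\[
I-\wh P=\frac1{2\pi\mathrm i}\oint_{|z|=\theta/2}(z-H-K)^{-1}dz .
\]
Expand the resolvent in powers of $K$. The term of order $k$ has norm at most $(2t/\theta)^k$. The terms of order zero and one are $I-P$ and $-(I-P)KH^+-H^+K(I-P)$. Summing the geometric series gives both bounds.
\end{proof}

\begin{lemma}\label{lem.lin}
Let the nonzero singular values of $L$ be at least $\theta$, and let $\|\wh L-L\|\le t\le\theta/4$.
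\begin{enumerate}
\item[(a)] If $\dim\ker L=k$, then orthonormal right singular vectors of $\wh L$ for its $k$ smallest singular values are each within $4t/\theta$ of the members of an orthonormal basis of $\ker L$.
\item[(b)] If $L$ is injective, $Lx=y$ and $\|\wh y-y\|\le t$, then $\|\wh L^+\wh y-x\|\le2t(1+\|x\|)/\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let the isometry $U$ have these vectors as columns, and let $P_0$ project onto $\ker L$. Then $\|\wh LU\|\le t$, so $\|LU\|\le2t$ and $\|U-P_0U\|\le2t/\theta\le1/2$. The isometric polar factor of $P_0U$ is within $2t/\theta$ of $P_0U$, and its columns are the required basis. For (b), use $\wh L^+\wh y-x=\wh L^+(\wh y-\wh Lx)$ and $\|\wh L^+\|\le2/\theta$.
\end{proof}

\begin{lemma}[\citealp{cw}, Theorem 8]\label{lem.cw}
Let $h$ be a nonzero real polynomial of degree at most $k$ in independent standard Gaussian variables. Then $\Pr(|h|\le u\,\E|h|)\le Cku^{1/k}$ for every $u>0$.
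\end{lemma}

\end{document}
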